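\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Cas}{\mathrm{Cas}}
\newcommand{\CUE}{\mathrm{CUE}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\title{Sine-kernel statistics for sparse directed quantum graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
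We study the local spectral statistics of quantum graphs built on $q$-regular directed graphs with $N$ bonds. The degree $q\ge2$ and the indecomposable vertex scattering matrix are fixed, and the bond lengths are rationally independent. We prove that, for all but a vanishing fraction of the graphs, the spectrum of the individual graph, averaged over the spectral parameter only, approaches the sine process as $N\to\infty$. This is the Bohigas--Giannoni--Schmit conjecture for these graphs. The form factor equals $\min(n,N)$ up to a stretched exponential error on both sides of the Heisenberg time. The correlation functions of the characteristic polynomials of all orders agree with those of the circular unitary ensemble up to a factor depending on the graph.
\end{abstract}

\section{Introduction}

Fix an integer $q\ge2$ and a matrix $\sigma\in U(q)$. For $N=qV$, a permutation $\pi\in S_N$ and phases $\varphi\in[0,2\pi)^N$, consider the sparse unitary matrices
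\begin{equation}\label{U}
U=D_\varphi S,\qquad S=P_\pi\Sigma,\qquad \Sigma=\underbrace{\sigma\oplus\dots\oplus\sigma}_{V},
\end{equation}
where $D_\varphi=\diag\{e^{i\varphi_j}\}$ and $P_\pi e_j=e_{\pi(j)}$. We assume that $\sigma$ is \emph{indecomposable}: the bipartite graph which joins row $i$ to column $j$ whenever $\sigma_{ij}\neq0$ is connected. Every matrix without zero entries, for instance the Fourier matrix, has this property.

The matrix $S$ describes a directed graph. Each block of $\Sigma$ is a vertex with $q$ in-ports and $q$ out-ports, both labelled by the indices of the block. The bond number $\pi(j)$ runs from the out-port $j$ to the in-port $\pi(j)$. A uniformly distributed $\pi$ gives the configuration model of a random $q$-regular digraph. Let the bonds have lengths $L_1,\dots,L_N$ and put
\[
L=\diag\{L_j\},\qquad |\Gamma|=\tr L .
\]
The operator $-i\,d/dx$ on $\bigoplus_jL^2[0,L_j]$ with the boundary condition $(\psi_j(0))_j=S(\psi_j(L_j))_j$ is self-adjoint. It is called a \emph{directed quantum graph} (see \cite{Car}). Its eigenvalues $\lambda_n$ are the zeros of $\det(1-e^{i\lambda L}S)$, and their mean spacing is $2\pi/|\Gamma|$.

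Bohigas, Giannoni and Schmit \cite{BGS} conjectured that the spectrum of a single quantum system with chaotic classical dynamics has the local statistics of a large random matrix. Kottos and Smilansky \cite{KS} proposed quantum graphs as a test case and confirmed the prediction numerically. For the matrices $D_\varphi S$ of directed graphs the conjecture was formulated by Tanner \cite{T01}, see also \cite{PZK}. Here the expected limit is that of the circular unitary ensemble (CUE), i.e.\ the determinantal process with the kernel $\sin\pi(x-y)/\pi(x-y)$, which we denote by $\mathrm{Sine}$. The prediction does not hold for all graphs, as the example of star graphs shows \cite{BK}.

The evidence for the conjecture has been mostly perturbative. Periodic orbit expansions give the first terms of the form factor at short times \cite{BSW}. Supersymmetric arguments \cite{GA}, \cite{PW} give the full answer for highly connected graphs, but without a rigorous bound on the neglected modes. The second correlation function of the characteristic polynomial was studied in \cite{T02}, \cite{HH}. As far as we know, the sine-kernel limit has not been proved for any family of quantum graphs of bounded degree. The nearest rigorous results concern adjacency matrices of random regular graphs: bulk universality is proved in \cite{BHKY} for growing degree, and in the recent preprint \cite{OAI} for fixed degree with weak diagonal disorder. In these results one averages over the graph. In the present paper the graph is frozen.

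We write $\mathbf P_\pi$, $\E_\pi$ for the uniform measure on $S_N$, and $\E_\varphi$ for the average over independent uniform phases at a fixed $\pi$. Our main result is
\begin{thm}\label{t:main}
Let $q\ge2$ and let $\sigma\in U(q)$ be indecomposable. For each $N$ let $L_1,\dots,L_N$ be rationally independent numbers from a fixed interval $[L_-,L_+]\subset(0,\infty)$, which do not depend on $\pi$. Then for every bounded vaguely continuous function $\mathcal F$ of a point configuration
\[
\lim_{\Lambda\to\infty}\frac1\Lambda\int_0^\Lambda \mathcal F\Big(\sum_n\delta_{(\lambda_n-\lambda)|\Gamma|/2\pi}\Big)\,d\lambda\ \longrightarrow\ \E\,\mathcal F(\mathrm{Sine}),\qquad N\to\infty,
\]
in $\mathbf P_\pi$-probability.
\end{thm}

By the Kronecker--Weyl theorem, the average over $\lambda$ of a continuous function of $e^{i\lambda L}S$ is the average $\E_\varphi$ of the same function of $U$. For the eigenvalues $e^{i\theta_j}$ of $U$ we obtain quantitative statements. Define the form factor and the correlation functions of the characteristic polynomials by
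\[
\mathsf K(n)=\E_\varphi|\tr U^n|^2,\qquad \mathsf F_k(\zeta)=\E_\varphi\prod_{j=1}^k\big|\det(1-e^{i\zeta_j/N}U)\big|^2 .
\]
\begin{thm}\label{t:quant}
Let $q,\sigma$ be as above and fix integers $k,A\ge1$. There is a tight sequence of random variables $W_N=W_N(\pi)$ with the following properties.
\begin{enumerate}
\item[(i)] If $u_1,\dots,u_k$ are trigonometric polynomials of degree at most $AN$ whose coefficients do not exceed $1/N$ in modulus, then
\[
\Big|(\E_\varphi-\E_{\CUE})\sum_{j_1,\dots,j_k\ \mathrm{distinct}}u_1(\theta_{j_1})\cdots u_k(\theta_{j_k})\Big|\le \frac{W_N}{N^2}.
\]
\item[(ii)] For $1\le n\le AN$,
\[
|\mathsf K(n)-\min(n,N)|\le W_N\exp\big\{-\tfrac14\min(n,|N-n|)^{9/10}\big\}.
\]
\item[(iii)] There is $\mathfrak a_k=\mathfrak a_k(\pi)$ with $|\mathfrak a_k|\le W_N$ such that for $\zeta\in[-A,A]^k$
\[
\big|\mathsf F_k(\zeta)-\mathfrak a_k\,\mathsf F_k^{\CUE}(\zeta)\big|\le \frac{W_N}{N}\,\mathsf F_k^{\CUE}(0).
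\]
\end{enumerate}
\end{thm}
The factor $\mathfrak a_k$ takes the place of the arithmetic factor in the moment conjecture of Keating and Snaith \cite{KeS}; we do not prove a lower bound for it. The theorems concern typical directed graphs. They do not cover a prescribed sequence of graphs, or the Laplacian on undirected graphs, where backscattering is present.

The idea of averaging determinants over a sparse pattern comes from the work of Afanasiev and Shcherbina \cite{AS} on characteristic polynomials of sparse non-Hermitian matrices. There the determinants are written with Grassmann variables, and the average over the sparse pattern leaves only a few collective variables. The universal behavior appears when an orbit of the unitary group dominates the resulting integral. For \eqref{U} we work with characters of $U(N)$, which involve commuting variables as well and reach the eigenvalues. The number of collective variables is then no longer bounded, but the space they span still has subexponential dimension. It is therefore enough to show, by operator norm bounds, that everything except the $U(N)$-invariant vectors is strongly damped. No saddle-point contribution has to be evaluated.

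Several ingredients have a history of their own. Fock space and character expansions of determinants go back to \cite{Z}, \cite{NZ}, \cite{BG}. Paying only the dimension of a symmetric subspace is the idea of the post-selection technique \cite{CKR}. A comparison of two-coordinate rotations with the Casimir operator is familiar from Kac's walk \cite{Mas}. The removal of graphs with small dense subgraphs follows \cite{Fr}, and the peeling in Lemma \ref{l:peel} is a variant of tree contraction \cite{MR}.

Section 2 expresses the averaged characters of $U$ as traces and performs the average over the graph. Section 3 proves that these characters decay. We treat spread out configurations in Section 3.1 and concentrated ones in Section 3.2, combine the bounds in Section 3.3, and deduce the theorems in Section 3.4. Constants $C,c>0$ may depend on $q,\sigma,k,A$.

\section{Trace representation for the averaged characters}

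Let $\chi_\tau$ be the irreducible character of $U(N)$ with highest weight $\tau_1\ge\dots\ge\tau_N$, and set
\[
\m_\tau=\m_\tau(\pi)=\E_\varphi\,\chi_\tau(U).
\]
The law of $U$ is invariant under $U\to e^{i\theta}U$, so $\m_\tau=0$ unless $\sum\tau_i=0$. For such $\tau$ let $\alpha$ be the partition formed by the positive $\tau_i$, and $\beta$ the one formed by the moduli of the negative $\tau_i$. Put $|\tau|=|\alpha|=|\beta|$ and
\[
\mathcal H_k=\Big\{\tau:\ \sum\tau_i=0,\ \alpha_{k+1}\le k,\ \beta_{k+1}\le k\Big\}.
\]
The set $\mathcal H_k$ has at most $(t+1)^{4k}$ elements with $|\tau|=t$.

Call a $U(N)$-module $\V$ \emph{$t$-admissible} if $\V=\W\otimes\overline{\W'}$, where each of $\W,\W'$ is a submodule of a space
\begin{equation}\label{amb}
\bigotimes_{i=1}^k\Sym^{n_i}\C^N\otimes\bigotimes_{i=k+1}^{2k}\textstyle\bigwedge^{n_i}\C^N\ \subset\ (\C^N)^{\otimes n},
\end{equation}
with the same total degree $n\le t$. Denote the action by $\rho$, and write $\rho(\pi)=\rho(P_\pi)$. Let $P_0$ be the orthogonal projection on the space $\V_0$ of vectors fixed by all diagonal unitary matrices. Let $E_{ij}$ be the action of the matrix units. On $\V_0$ we consider the operators
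\[
T=P_0\,\rho(\Sigma)P_0,\qquad \Cas=\sum_{i,j}E_{ij}E_{ji}.
\]
\begin{prop}\label{p:repr}
Let $\tau\in\mathcal H_k$ and $t=|\tau|\ge1$. There are a number $c(\tau)\ge Nt$ and at most $(t+1)^{2k}$ $t$-admissible modules $\V^\gamma$, with signs, such that for all $\pi$ and all integers $p\ge0$
\begin{equation}\label{repr}
c(\tau)^p\,\m_\tau=\sum_\gamma\pm\tr_{\V_0^\gamma}\big(\rho(\pi)\,T\,\Cas^p\big).
\end{equation}
\end{prop}

\subsection{Grassmann and commuting variables: basic formulas}

The Gaussian integrals over a Grassmann vector and over a complex vector give
\[
\det(1+xU)=\sum_nx^n\tr\textstyle\bigwedge^nU,\qquad {\det}^{-1}(1-yU)=\displaystyle\sum_ny^n\tr\Sym^nU,\quad |y|<1 .
\]
Thus the traces over \eqref{amb} are the Taylor coefficients of a ratio of $k$ by $k$ characteristic polynomials. The space \eqref{amb} consists of polynomials in $k$ commuting and $k$ Grassmann vectors. It has a basis of monomials, which $S_N$ permutes up to signs.

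A \emph{pattern} is a vector $\ba\in\mathbb Z_{\ge0}^N$ with $\sum a_j=n$. Let $P_\ba$ be the projection on the tensor product of the spaces of weight $\ba$ in $\W$ and in $\W'$. Then $P_0=\sum_\ba P_\ba$. We identify a function $g$ of the pattern with the operator $\sum g(\ba)P_\ba$ on $\V_0$.

For a pair $e=\{i,j\}$ let $\Pi_e$ be the projection on the vectors fixed by the group $U(2)$ acting on the coordinates $i,j$. For a vertex $v$ let $\Pi_v$ be the analogous projection for the group $U(q)$ of its block. These projections preserve $\V_0$ and commute with $\Cas$. The projection $\Pi_e$ also commutes with $a_i+a_j$ and with $a_l$, $l\notin e$. On $\V_0$ all $E_{ii}$ vanish, so
\[
\Cas=\sum_{e}X_e,\qquad X_{\{i,j\}}=2E_{ij}E_{ji}=2E_{ji}E_{ij}\ge0 .
\]
The operator $X_e$ commutes with $\Pi_e$ and with $a_i+a_j$, and $X_e\Pi_e=0$.

\begin{lem}\label{l:cas}
We have $X_{\{i,j\}}\le8(a_ia_j+a_i+a_j)$ on $\V_0$. Moreover, $P_\ba\Cas^pP_\bc=0$ unless $\|\ba-\bc\|_1\le2p$.
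\end{lem}
\begin{proof}
Write $E_{ji}=E^+_{ji}+E^-_{ji}$ for the actions on the two factors of $\V$. The operator $E^+_{ji}$ changes one tensor index from $i$ to $j$. A basis tensor of weight $\ba$ has $a_i$ images, and each image has $a_j+1$ preimages. By the Schur test, $\|E^+_{ji}P_\ba\|^2\le a_i(a_j+1)$. In the same way $\|E^-_{ji}P_\ba\|^2\le a_j(a_i+1)$. For each of $E^\pm_{ji}$ different patterns have orthogonal images. Since $E_{ij}=E_{ji}^*$, the first claim follows. The second holds because $X_e$ changes $(a_i,a_j)$ by $0$ or $\pm(1,-1)$.
\end{proof}

\subsection{Proof of Proposition \ref{p:repr}}

The partitions $\alpha$ and $\beta$ have at most $N$ parts in total. In this case Koike's formula \cite{Ko} states that
\begin{equation}\label{koike}
\chi_\tau(U)=\sum_{\gamma}(-1)^{|\gamma|}\,s_{\alpha/\gamma}(U)\,\overline{s_{\beta/\gamma'}(U)},
\end{equation}
where $s_{\alpha/\gamma}$ is the skew Schur function, $\gamma'$ is the conjugate partition, and the sum is over $\gamma\subset\alpha$ with $\gamma'\subset\beta$. Such a $\gamma$ is determined by its first $k$ rows and first $k$ columns, so there are at most $(t+1)^{2k}$ terms.

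By the Littlewood--Richardson rule \cite{Mac}, cutting a skew diagram between two rows, or between two columns, can only increase the multiplicities in its Schur function. Cut $\alpha/\gamma$ into its first $k$ rows and the at most $k$ columns that remain. This shows that $s_{\alpha/\gamma}$ is the character of a submodule of a space \eqref{amb}. The same applies to $s_{\beta/\gamma'}$. Hence each term of \eqref{koike} is, up to sign, the character of a $t$-admissible module $\V^\gamma$.

The Casimir operator is a scalar on each irreducible module. Therefore \eqref{koike} implies
\[
c(\tau)^p\chi_\tau(U)=\sum_\gamma(-1)^{|\gamma|}\tr_{\V^\gamma}\big(\rho(U)\Cas^p\big),\qquad c(\tau)=\sum_i\tau_i^2+\sum_{i<j}(\tau_i-\tau_j).
\]
If $\alpha$ has $l$ parts, then $c(\tau)\ge\sum_{i\le l<j}(\tau_i-\tau_j)=Nt$. Finally, $\E_\varphi\rho(D_\varphi)=P_0$ commutes with $\rho(\pi)$ and $\Cas$, which gives \eqref{repr}. \qed

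\subsection{Averaging over the graph}

For an operator $H$ on $\V_0$ put $[H]=\E_\pi\,\rho(\pi)^{-1}H\rho(\pi)$.

\begin{lem}\label{l:avg}
Let $\V$ be $t$-admissible, $t\ge1$. For every operator $H$ on $\V_0$ which does not depend on $\pi$,
\[
\E_\pi\big|\tr\rho(\pi)H\big|^2\le\mathcal D_t\,\min\big\{\|[H^*H]\|,\ \|[HH^*]\|\big\},\qquad \log\mathcal D_t= Ct^{1-\frac1{8k+1}}\log(t+1).
\]
\end{lem}
\begin{proof}
Decompose $\V_0$ orthogonally into irreducible $S_N$-modules. Let the module $\nu$, of dimension $d_\nu$, occur $m_\nu$ times. Denote the projections on its copies by $P_{\nu,i}$ and the corresponding diagonal blocks of $H$ by $H_{\nu,i}$. By Schur orthogonality and the Cauchy--Schwarz inequality,
\[
\E_\pi\big|\tr\rho(\pi)H\big|^2=\sum_\nu\frac1{d_\nu}\Big\|\sum_iH_{\nu,i}\Big\|_2^2\le\sum_\nu\frac{m_\nu}{d_\nu}\sum_i\tr H^*HP_{\nu,i}.
\]
Since $P_{\nu,i}$ commutes with $\rho(\pi)$, we may replace $H^*H$ by $[H^*H]$. The right side is thus at most $\|[H^*H]\|\sum m_\nu^2$. Complex conjugation of the trace gives the same bound with $HH^*$.

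The number $\sum m_\nu^2$ is the dimension of the commutant of $S_N$ on $\V_0$. It does not exceed the number of $S_N$-orbits on pairs of monomials in the product of the two spaces \eqref{amb}. Such a pair assigns to each $j\le N$ a vector of $8k$ exponents, and all exponents add up to at most $4t$. Its orbit is determined by the multiset of the non-zero vectors. Fix $u\ge1$. There are at most $(u+1)^{8k}$ vectors with sum at most $u$, and each occurs at most $4t$ times. The multiset contains at most $4t/u$ other vectors, and each of them takes one of at most $(4t+1)^{8k}$ values. Hence
\[
\log\sum m_\nu^2\le\big((u+1)^{8k}+32kt/u\big)\log(4t+1).
\]
Take $u=t^{1/(8k+1)}$.
\end{proof}

The multisets counted in this proof are the collective variables of our problem. If only Grassmann variables are present, the exponents are bounded and the count is polynomial in $N$. This is the situation of a finite-dimensional integral, as in \cite{AS}.

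\section{Asymptotic analysis}

Both theorems will follow from
\begin{prop}\label{p:decay}
For any $k,A\ge1$ there are sets $\mathcal G_N\subset S_N$ with $\mathbf P_\pi(\mathcal G_N)\ge1-C/N$ such that
\[
\E_\pi\big\{\mathbf 1_{\mathcal G_N}|\m_\tau|^2\big\}\le C\exp\big\{-|\tau|^{1-\frac1{10k}}\big\}\qquad\text{for all }\tau\in\mathcal H_k,\ |\tau|\le AN .
\]
\end{prop}

In Sections 3.1--3.3, $\V$ is a $t$-admissible module and $t_0\le t\le AN$, where $t_0=t_0(q,\sigma,k,A)$ is sufficiently large. We set
\begin{equation}\label{par}
\ell=t^{\frac1{30k}},\qquad p=\lfloor t\ell^{-3}\rfloor,\qquad \eta=\frac1{512(A+2)},\qquad \cL=\frac{\Cas}{Nt}.
\end{equation}
Note that $\log\mathcal D_t=o(p)$ as $t\to\infty$. By Lemma \ref{l:cas}, $0\le\cL\le C_1:=4(A+2)$ on $\V_0$. Put
\[
h(\ba)=\sum_j(a_j-\ell)_+ ,
\]
and let $Q$ be the projection on the patterns with $h(\ba)\le\eta t$. Both $\cL$ and $Q$ commute with $\rho(\pi)$.

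\subsection{Spread out patterns}

We first show that a vertex damps everything but its invariant vectors.
\begin{lem}\label{l:gap}
There is $\omega=\omega(\sigma)\in(0,1)$ such that $T^*T\le\prod_v(1-\omega+\omega\Pi_v)$ on $\V_0$.
\end{lem}
\begin{proof}
Let $\mathbb T\subset U(q)$ be the diagonal torus and $\mathbb T'=\sigma^*\mathbb T\sigma$. Consider the complex Lie algebra generated by the Lie algebras of these tori. It contains the diagonal matrices, so together with any matrix it contains the matrix units of all non-zero entries of that matrix. It also contains the matrices $(\bar\sigma_{li}\sigma_{lj})_{i,j}$ for all $l$. Since $\sigma$ is indecomposable, it is all of $\mathfrak{gl}_q$. Hence $U(q)=\bigcup_m(\mathbb T\mathbb T')^m$. By Baire's theorem one of these compact sets has an interior point, and by compactness $U(q)=(\mathbb T\mathbb T')^{m}$ for some $m$.

In any unitary representation of $U(q)$, let $P,P',\Pi$ be the projections on the vectors fixed by $\mathbb T,\mathbb T',U(q)$. Take a unit vector $\xi=P\xi$ with $\Pi\xi=0$, and let $d=\|\xi-P'\xi\|$. Each element of $\mathbb T'$ moves $\xi$ by at most $2d$, so each element of $U(q)$ moves it by at most $2md$. Averaging over $U(q)$ gives $1\le2md$. Therefore
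\[
\|P\rho(\sigma)\xi\|^2=\|P'\xi\|^2=1-d^2\le1-\omega,\qquad\omega=(2m)^{-2}.
\]
The operator $T$ is the product of the operators $P\rho(\sigma)P$ of the individual vertices, and the groups of different vertices commute. Multiplying the bounds proves the lemma.
\end{proof}

\begin{lem}\label{l:light}
The operator $H_1=T\cL^pQ$ satisfies $\|[H_1^*H_1]\|\le2\cdot4^{-p}$.
\end{lem}
\begin{proof}
Fix a unit vector $\Psi\in\V_0$ and put $\Phi=\cL^pQ\Psi$. Then $\|\Phi\|\le C_1^p$. By Lemma \ref{l:cas}, $\Phi$ is supported on patterns with $h\le\eta t+p\le2\eta t$.

For a set $M$ of disjoint pairs write $\Pi_M=\prod_{e\in M}\Pi_e$ and $\Phi_M=\Pi_M\Phi$. Let
\[
u_m=\E_M\|\Phi_M\|^2,\qquad w_m=\E_M\langle\Phi_M,\cL\Phi_M\rangle,
\]
where $M$ is a uniformly chosen set of $m$ disjoint pairs. The sequence $u_m$ is non-increasing. Put $m_0=\lfloor\min\{\eta N/8,\ \omega V/2\}\rfloor$.

The product in Lemma \ref{l:gap} is the expectation of $\prod_{v\in\mathcal S}\Pi_v$, where $\mathcal S$ contains each vertex independently with probability $\omega$. With probability at least $1-e^{-cN}$ we have $|\mathcal S|\ge m_0$. On this event choose one pair of indices in each of $m_0$ blocks of $\mathcal S$. For the resulting set $M$ we have $\prod_{v\in\mathcal S}\Pi_v\le\Pi_M$. Conjugation by $\rho(\pi)$ makes $M$ uniform, so
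\[
\langle\Psi,[H_1^*H_1]\Psi\rangle=\E_\pi\|T\rho(\pi)\Phi\|^2\le u_{m_0}+C_1^{2p}e^{-cN}.
\]
The last term is at most $4^{-p}$, because $p=o(t)$ and $t\le AN$. It remains to prove that $u_{m_0}\le4^{-p}$.

\emph{Upper bound for $w_m$.} Let $m<m_0$. Adding a random pair to $M$ gives
\begin{equation}\label{step}
u_m-u_{m+1}=\binom{N-2m}{2}^{-1}\E_M\sum_{e\text{ avoids }M}\langle\Phi_M,(1-\Pi_e)\Phi_M\rangle .
\end{equation}
For $e=\{i,j\}$, Lemma \ref{l:cas} and the relation $X_e\Pi_e=0$ give
\[
X_e\le64\ell^2(1-\Pi_e)+8(a_ia_j+a_i+a_j)\mathbf 1_{a_i+a_j>4\ell}.
\]
We use this for the pairs which avoid $M$, and Lemma \ref{l:cas} itself for the others. Let $a_M$ be the sum of $a_j$ over the $2m$ indices covered by $M$, and let $h_{M^c}$ be the sum of $(a_j-\ell)_+$ over the remaining indices. The sum of $a_ia_j+a_i+a_j$ over the pairs meeting $M$ is at most $(t+N)a_M+2mt$. In a pair with $a_i+a_j>4\ell$ the larger entry, say $a_i$, satisfies $a_i\le2(a_i-\ell)$, and $a_ia_j+a_i+a_j\le a_i(a_j+2)$. So such pairs avoiding $M$ contribute at most $2(t+2N)h_{M^c}$. Thus
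\begin{equation}\label{casM}
\Cas\le64\ell^2\sum_{e\text{ avoids }M}(1-\Pi_e)+8(A+2)N(a_M+2h_{M^c})+16mt .
\end{equation}

Both $a_M$ and $h_{M^c}$ commute with $\Pi_M$. In particular, $h_{M^c}\le2\eta t$ on the support of $\Phi_M$. For a fixed pattern with $h\le2\eta t$ we have $a_M\le2\eta t+Z$, where $Z$ is the sum of $\min(a_j,\ell)$ over the indices covered by $M$. This is a sum of a sample without replacement from numbers in $[0,\ell]$, with mean at most $2mt/N\le\eta t/4$. Its exponential moments are at most those for sampling with replacement \cite[Theorem 4]{Ho}. Hence
\[
\mathbf P_M(Z>\eta t)\le\exp\{-\eta t/\ell+(e-1)\eta t/4\ell\}\le e^{-\eta t/2\ell},
\]
and so
\[
\E_M\|\mathbf 1_{a_M>3\eta t}\Phi_M\|^2\le\E_M\|\mathbf 1_{a_M>3\eta t}\Phi\|^2\le C_1^{2p}e^{-\eta t/2\ell}.
\]
Insert $a_M\le3\eta t+t\mathbf 1_{a_M>3\eta t}$ into \eqref{casM}. With \eqref{step} and $64(A+2)\eta=1/8$ we obtain
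\begin{equation}\label{wm}
w_m\le\frac{32\ell^2N}{t}(u_m-u_{m+1})+\frac{u_m}8+8(A+2)C_1^{2p}e^{-\eta t/2\ell}.
\end{equation}
The last term is at most $4^{-p}/8$, since $p=o(t/\ell)$.

\emph{Lower bound for $w_m$.} The operators $\Pi_M$ and $\cL$ commute. Hence $u_m$ and $w_m$ are the moments of order $2p$ and $2p+1$ of one measure on $[0,\infty)$ of mass at most $1$, namely the spectral measure of $\cL$ in the vector $\Pi_MQ\Psi$, averaged over $M$. By H\"older's inequality, $w_m\ge u_m^{1+1/2p}$.

Suppose that $u_{m_0}>4^{-p}$. Then $u_m>4^{-p}$ and $w_m\ge u_m/2$ for all $m<m_0$. Now \eqref{wm} gives $u_{m+1}\le u_m\big(1-t/(128\ell^2N)\big)$. Since $m_0\ge cN$ and $p=o(t/\ell^2)$, we get $u_{m_0}\le C_1^{2p}e^{-ct/\ell^2}<4^{-p}$, a contradiction.
\end{proof}

\subsection{Concentrated patterns}

In a matrix element $P_\bb TP_\ba$ we regard $a_j$ as the load of the in-port $j$ and $b_j$ as the load of the out-port $j$. The element vanishes unless at every vertex $v$ the in-loads and the out-loads have the same sum $s_v$. We consider only such pairs $(\ba,\bb)$. Let
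\[
y_v=2s_v-\max_{j\in v}a_j-\max_{j\in v}b_j,\qquad d_v=(s_v-Ky_v)_+ ,
\]
where $K=K(\sigma)\ge1$ is chosen in the next lemma. The \emph{defect} $d_v$ is large when almost all of the load enters through one port and leaves through one port. Put
\[
X=\{v:s_v>\ell\},\qquad d(\ba,\bb)=\sum_{v\in X}d_v .
\]

\begin{lem}\label{l:defect}
For a suitable $K$, the sum $T'$ of $P_\bb TP_\ba$ over all pairs with $d(\ba,\bb)\ge t\ell^{-1/2}$ satisfies $\|T'\|\le\exp\{-ct\ell^{-1/2}\}$.
\end{lem}
\begin{proof}
Indecomposability implies $|\sigma_{ij}|<1$ for all $i,j$. Choose $c_0>0$ with $e^{c_0}\max|\sigma_{ij}|<1$, and then $\varepsilon\in(0,1)$ so small that $\|G\sigma G'\|\le1$ for all $i,j$. Here $G$ is diagonal with $e^{c_0}$ in place $i$ and $\varepsilon$ elsewhere, and $G'$ is diagonal with $1$ in place $j$ and $\varepsilon$ elsewhere. Put $K=1+c_0^{-1}\log(1/\varepsilon)$.

The operator $T'$ is block diagonal with respect to the vector $(s_v)$, so we may fix this vector, and with it the set $X$. Fix also the in-loads and out-loads at the vertices of $X$. Let $P'$ and $P$ be the corresponding projections, with no further restriction outside $X$.

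At each $v\in X$ with $d_v>0$ take the matrices $G,G'$ for an out-port $i$ and an in-port $j$ of maximal load. At all other vertices take identity matrices. Denote the direct sums by $\mathbf G,\mathbf G'$. On the ranges of $P$ and $P'$ the operators $\mathbf G^{\otimes n}\otimes1$ and $\mathbf G'^{\otimes n}\otimes1$ are scalars. Hence
\[
PTP'=\prod_{v\in X,\ d_v>0}e^{-c_0\max_{j\in v}b_j}\,\varepsilon^{-y_v}\cdot P\big((\mathbf G\Sigma\mathbf G')^{\otimes n}\otimes\bar\Sigma^{\otimes n}\big)P' .
\]
The last operator is a contraction, and $\max_{j\in v}b_j\ge s_v-y_v$. So $\|PTP'\|\le e^{-c_0d(\ba,\bb)}$. Since $|X|\le t/\ell$, there are at most $(t+1)^{2qt/\ell}$ choices of the loads on $X$. The logarithm of this number is $o(t\ell^{-1/2})$, and the lemma follows.
\end{proof}

Call a vertex \emph{crowded} in a pattern if at least two entries of its block are $\ge\ell'=\ell/(4qK)$. Let $\cC$ be the projection on the patterns with at least $r=\lceil t\ell^{-3/2}\rceil$ crowded vertices.

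\begin{lem}\label{l:crowd}
We have $\|[\cC]\|\le e^{-r}$.
\end{lem}
\begin{proof}
The operator $[\cC]$ is a function of the pattern. Its value is the probability that a random rearrangement of the pattern has at least $r$ crowded vertices. At most $t/\ell'$ entries are $\ge\ell'$, so this probability is at most
\[
\binom Vr\binom q2^r\Big(\frac t{\ell'N}\Big)^{2r}\le\Big(\frac{Ct^2}{\ell^2Nr}\Big)^r\le(C\ell^{-1/2})^r\le e^{-r}.\qedhere
\]
\end{proof}

The configurations not covered by Lemmas \ref{l:light}--\ref{l:crowd} do not occur on a typical graph. Choose an integer $J>4$, and then $\delta>0$, such that
\begin{equation}\label{J}
\frac{\log(2K+1)}{\log(J/4)}\le\frac1{120k},\qquad e\,2^q\delta^{1/J}\le\frac12 .
\end{equation}
Let $\mathcal G_N$ be the set of $\pi$ for which every set $Y$ of at most $\delta V$ vertices spans at most $(1+1/J)|Y|$ bonds. If this fails for a set of size $j$, then $m=j+\lfloor j/J\rfloor+1$ of its out-ports are mapped to its in-ports. Therefore
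\begin{equation}\label{good}
\mathbf P_\pi(\mathcal G_N^c)\le\sum_{j\le\delta V}\binom Vj2^{qj}\Big(\frac jV\Big)^{m}\le\frac1{\delta V}\sum_{j\ge1}j\,(e\,2^q\delta^{1/J})^j\le\frac CN .
\end{equation}

\begin{lem}\label{l:peel}
Let $\pi\in\mathcal G_N$. Suppose that each of $\ba,\bb$ has fewer than $r$ crowded vertices, and that
\[
d(\ba,\bb)<t\ell^{-1/2},\qquad\sum_j|b_j-a_{\pi(j)}|\le2p .
\]
Then $h(\ba)\le\eta t/2$.
\end{lem}
\begin{proof}
If $v\in X$ is crowded in neither pattern, then $y_v\le2q\ell'$ and so $d_v\ge\ell/2$. Hence $|X|\le Ct\ell^{-3/2}$, which is at most $\delta V$. Since $h(\ba)\le\sum_{v\in X}s_v$, it suffices to bound the last sum.

For a bond $e$ let $\varepsilon_e$ be the modulus of the difference of the loads at its two ends, so that $\sum\varepsilon_e\le2p$. For $Y\subset X$, call a port of a vertex of $Y$ \emph{open} if its bond has the other end outside $Y$. Let $o_v$ be the total load of the open ports of $v$, and let $\deg v$ be the number of its other ports. Define
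\[
\cB(Y)=\sum_{v\in Y}(o_v+d_v)+\sum_{e\text{ inside }Y}\varepsilon_e .
\]
The load of an open port of $X$ is at most $\ell+\varepsilon_e$. Consequently
\begin{equation}\label{BX}
\cB(X)\le2q\ell|X|+2p+d(\ba,\bb)\le Ct\ell^{-1/2}.
\end{equation}
We shrink $Y$ by two operations.

(a) \emph{Delete all vertices of degree at most $1$.} At such a vertex all in-ports or all out-ports are open, so $s_v\le o_v$. Its deletion opens at most one port of a surviving vertex, and the load of that port is at most $s_v+\varepsilon_e$. So $\cB$ does not increase, and the sum of $s_v$ over the deleted vertices is at most $\cB(Y)$.

(b) \emph{Delete all vertices of degree at most $2$.} If such a vertex has two non-open ports of the same kind, then $s_v\le o_v$. Otherwise $y_v\le o_v$. In both cases $s_v\le Ko_v+d_v$, so the sum of $s_v$ over the deleted vertices is at most $K\cB(Y)$. The newly opened ports have total load at most twice this sum, plus the $\varepsilon_e$ of their bonds. So the new value of $\cB$ is at most $(2K+1)\cB(Y)$.

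One round, starting from $Y$, goes as follows. Among $J$ successive applications of (a), at least one deletes at most $|Y|/J$ vertices. Stop just before that application, at a set $Y_1$, and apply (b). The set $Y_1$ has at most $|Y|/J$ vertices of degree at most $1$. Since $\pi\in\mathcal G_N$, we have $\sum_{v\in Y_1}(\deg v-2)\le2|Y|/J$. So $Y_1$ has at most $4|Y|/J$ vertices of degree at least $3$, and only these survive.

A round thus divides $|Y|$ by at least $J/4$, multiplies $\cB$ by at most $2K+1$, and deletes vertices with $\sum s_v\le(J+K)\cB(Y)$. Starting from $X$, nothing is left after $1+\lfloor\log t/\log(J/4)\rfloor$ rounds. By \eqref{J} and \eqref{BX},
\[
\sum_{v\in X}s_v\le2(J+K)\,t^{\frac1{120k}}\,\cB(X)\le Ct\ell^{-1/4}\le\eta t/2 .\qedhere
\]
\end{proof}

\subsection{Trace estimates}

\begin{proof}[Proof of Proposition \ref{p:decay}]
The bound on $\mathbf P_\pi(\mathcal G_N)$ is \eqref{good}, and $\m_0=1$. Let $t=|\tau|$. For $1\le t<t_0$ the claim follows from \eqref{repr} with $p=0$ and Lemma \ref{l:avg} with $H=T$.

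Let $t\ge t_0$ and let $\V$ be $t$-admissible. Put $R=\cL^p(1-Q)$ and write $T\cL^p=H_1+\dots+H_5$, where $H_1=T\cL^pQ$ and
\begin{align*}
H_2&=T\,\cC R,& H_3&=\cC\,T(1-\cC)R,\\
H_4&=(1-\cC)T'(1-\cC)R,& H_5&=(1-\cC)(T-T')(1-\cC)R .
\end{align*}
We have $\|T\|\le1$ and $\|R\|\le C_1^p$, and $R$ commutes with $\rho(\pi)$. Lemmas \ref{l:defect} and \ref{l:crowd} give
\[
\|[H_2^*H_2]\|\le C_1^{2p}e^{-r},\qquad\|[H_3H_3^*]\|\le C_1^{2p}e^{-r},\qquad\|H_4\|\le C_1^pe^{-ct\ell^{-1/2}}.
\]
By \eqref{par}, $p=o(r)$ and $p=o(t\ell^{-1/2})$. Together with Lemmas \ref{l:avg} and \ref{l:light} this yields
\[
\E_\pi|\tr\rho(\pi)H_i|^2\le2\mathcal D_t4^{-p},\qquad i=1,\dots,4 .
\]

The trace of $\rho(\pi)H_5$ is a sum of the terms $\tr\big(\rho(\pi)P_\bb TP_\ba\cL^pP_\bc\big)$. In each of them $h(\bc)>\eta t$, $d(\ba,\bb)<t\ell^{-1/2}$, and both $\ba$ and $\bb$ have fewer than $r$ crowded vertices. A term can be non-zero only if $c_{\pi(j)}=b_j$ for all $j$ and $\|\ba-\bc\|_1\le2p$. But then $h(\ba)>\eta t-p>\eta t/2$, which Lemma \ref{l:peel} excludes for $\pi\in\mathcal G_N$. So $\tr\rho(\pi)H_5=0$ on $\mathcal G_N$.

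Divide \eqref{repr} by $(Nt)^p$ and use $c(\tau)\ge Nt$. We obtain
\[
\E_\pi\{\mathbf 1_{\mathcal G_N}|\m_\tau|^2\}\le C(t+1)^{4k}\mathcal D_t4^{-p}\le e^{-p-1}\le\exp\big\{-t^{1-\frac1{10k}}\big\},
\]
because $\log\mathcal D_t=o(p)$ and $\log4>1$.
\end{proof}

\subsection{Passage to the correlation functions}

By Proposition \ref{p:decay}, the variables
\[
W^{(k,A)}=\sum_{\tau\in\mathcal H_k,\ |\tau|\le AN}|\m_\tau|\exp\big\{\tfrac14|\tau|^{1-\frac1{10k}}\big\}
\]
have bounded expectation on $\mathcal G_N$, so they form a tight sequence. We prove Theorem \ref{t:quant} with $W_N=C\big(W^{(k,k(A+1))}+W^{(1,A)}\big)$.

\begin{proof}[Proof of Theorem \ref{t:quant}]
(i) Put $x_j=e^{i\theta_j}$, $\Delta_\nu=\det\{x_j^{\nu_l}\}_{j,l}$ and $w=(N-1,\dots,1,0)$. Weyl's formula reads $\chi_\tau=\Delta_{\tau+w}/\Delta_w$. For integers $n_1,\dots,n_k$,
\begin{equation}\label{move}
\sum_{j_1,\dots,j_k\ \mathrm{distinct}}x_{j_1}^{n_1}\cdots x_{j_k}^{n_k}=\sum_{j_1,\dots,j_k\ \mathrm{distinct}}\frac{\Delta_{w+n_1e_{j_1}+\dots+n_ke_{j_k}}}{\Delta_w}.
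\end{equation}
Think of the entries of $w$ as particles at $0,\dots,N-1$. Each term on the right moves $k$ of them, and it equals $0$ or $\pm\chi_\tau$. We may assume $\sum n_i=0$, since otherwise both averages vanish. At most $k$ particles leave $[0,N-1]$, so $\tau\in\mathcal H_k$. If all $|n_i|\le AN$, then $|\tau|\le k(A+1)N$.

The terms with $\tau=0$ give exactly the CUE average. Fix $\tau\ne0$. The sum of the positions is conserved, so at least two of the initial positions are vacant in $\tau+w$. They must be among the positions of the moved particles. Hence there are at most $k!N^{k-2}$ choices of $(j_1,\dots,j_k)$, and for each of them at most $k!$ choices of $(n_1,\dots,n_k)$. The Fourier coefficients of $u_1,\dots,u_k$ contribute a factor at most $N^{-k}$. So the difference in (i) is at most $(k!)^2N^{-2}\sum_\tau|\m_\tau|$.

(ii) We have $|\tr U^n|^2=N+\sum_{i\ne j}x_i^n\bar x_j^n$. Apply \eqref{move}: one particle moves from $a$ to $a+n$, and another from $b$ to $b-n$. The $(N-n)_+$ terms with $b=a+n$ are equal to $-1$. In every other non-zero term $a+n\ge N$ and $b-n<0$. These terms are $\pm\chi_\tau$ with distinct $\tau\in\mathcal H_1$, and
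\[
|\tau|=a+n-\max(a,b)=\min(n,\,n+a-b).
\]
The constraints on $a$ and $b$ give $n+a-b>|N-n|$. This proves (ii).

(iii) Put $y_j=e^{i\zeta_j/N}$. Replace $U$ by $-U$ and use $\overline{\det(1+yU)}=\bar y^N\det U^{-1}\det(1+yU)$ for $|y|=1$. The dual Cauchy identity \cite{Mac} gives
\[
\mathsf F_k(\zeta)=\prod_j\bar y_j^N\sum_\tau\m_\tau\,s_{\mu(\tau)}(y,y),\qquad\mu(\tau)=(N-\beta'_k,\dots,N-\beta'_1,\alpha'_1,\dots,\alpha'_k).
\]
The sum is over $\tau$ with $\sum\tau_i=0$ and all $|\tau_i|\le k$, so $\tau\in\mathcal H_k$ and $|\tau|\le kN$. The term $\tau=0$ is $\mathsf F_k^{\CUE}(\zeta)$.

Let $g_\tau$ be the product of the dimensions of the $U(k)$-modules with highest weights $\alpha'$ and $\beta'$. It is bounded by a polynomial in $|\tau|$. By Weyl's dimension formula, $s_{\mu(\tau)}(1)/s_{\mu(0)}(1)$ equals $g_\tau$ times $k^2$ factors from $[0,1]$, each of which is at least $1-2|\tau|/N$. Next, the Harish-Chandra--Itzykson--Zuber formula (see \cite{Me}) and Weyl's formula give
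\[
\frac{s_\mu(y,y)}{s_\mu(1)}=\mathcal J(\zeta/N)\int_{U(2k)}\exp\Big\{\frac iN\tr\big(\diag(\zeta,\zeta)\,u\,\diag\{\mu_l+2k-l\}\,u^*\big)\Big\}\,du ,
\]
where $\mathcal J$ does not depend on $\mu$ and is bounded near $0$. This expression changes by at most $C|\tau|/N$ when $\mu(0)$ is replaced by $\mu(\tau)$. Summing over $\tau$ gives (iii) with $\mathfrak a_k=\sum_\tau g_\tau\m_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Put $U(\lambda)=e^{i\lambda L}U$. Its eigenphases can be chosen as real analytic functions $\theta_j(\lambda)$. By first order perturbation theory \cite{Kato}, the derivatives of the branches passing through an eigenvalue $z$ are the eigenvalues of $P_zLP_z$ on the range of the spectral projection $P_z$. So $\theta_j'\in[L_-,L_+]$.

The zeros $\lambda_*$ of $\det(1-U(\lambda))$ are real, and their orders are the dimensions of the kernels. By Hurwitz's theorem they depend continuously on $\varphi$. Hence, by the Kronecker--Weyl theorem, the limit $\Lambda\to\infty$ exists and equals $\E_\varphi\mathcal F(\Xi)$, where $\Xi=\sum\delta_{\lambda_*|\Gamma|/2\pi}$. We compare $\Xi$ with
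\[
\Xi'=\sum_{j,\ m\in\mathbb Z}\delta_{-N(\theta_j(0)-2\pi m)/2\pi}.
\]
The relation between these two processes is studied in \cite{BW}. The estimate \eqref{qe} below is the usual quantum ergodicity argument (cf.\ \cite{BKS}).

\emph{Step 1: $\Xi$ is close to $\Xi'$.} Let $\bar L=|\Gamma|/N$, $f=L-\bar L$ and $g\in C_c^1(\mathbb R)$. Each branch $\vartheta=\theta_j-2\pi m$ has exactly one zero $\lambda_*$, and
\[
\vartheta(0)+\bar L\lambda_*=-\int_0^{\lambda_*}(\vartheta'-\bar L)\,d\lambda .
\]
The branch contributes to $\Xi(g)$ or $\Xi'(g)$ only if $|\lambda_*|\le R/N$, where $R=R(g,L_\pm)$. In that case $|\vartheta|\le2RL_+/N$ on $[-R/N,R/N]$. Therefore
\[
|\Xi(g)-\Xi'(g)|\le C_gN\int_{-R/N}^{R/N}\ \sum_{|\arg z|\le2RL_+/N}\|P_z(\lambda)fP_z(\lambda)\|_1\,d\lambda .
\]
The law of $U(\lambda)$ does not depend on $\lambda$ and is invariant under rotations. It follows that
\[
\E_\varphi|\Xi(g)-\Xi'(g)|\le C_g\,\epsilon_N,\qquad\epsilon_N=\frac1N\,\E_\varphi\sum_z\|P_zfP_z\|_1 .
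\]
For any fixed $m$, the matrix $m^{-1}\sum_{s<m}U^{-s}fU^s$ has the same blocks $P_zfP_z$ as $f$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{qe}
\E_\pi\epsilon_N^2\le\frac{\|f\|^2}m+\max_{1\le s<m}\Big|\frac1N\sum_{i,j}f_if_j\,\E_\pi\E_\varphi|(U^s)_{ij}|^2\Big| .
\end{equation}
Fix $j$ and $s$, and reveal $\pi$ along all directed paths of $s-1$ steps from the bond $j$. With probability $1-O(1/N)$ all the vertices met are distinct. Then $\sum_if_i|(U^s)_{ij}|^2$ is a convex combination, with weights that are already known, of the values $f_{\pi(l)}$ at unrevealed out-ports $l$. Each such $\pi(l)$ is uniform on all but a bounded number of indices, and $\sum f_i=0$. So the maximum in \eqref{qe} is $O(1/N)$ for fixed $m$. Hence $\epsilon_N\to0$ in probability.

\emph{Step 2: $\Xi'$ tends to the sine process.} Realize all the permutations on one probability space. Every subsequence has a further subsequence along which, almost surely, $\epsilon_N\to0$ and $W_N/N^2\to0$ for all $k$ and $A$. It suffices to prove the convergence along such a realization.

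Let $g$ be a real Schwartz function whose Fourier transform has compact support. By Poisson summation, $\Xi'(g)=\sum_ju(\theta_j)$, where $u$ is a trigonometric polynomial of degree $O(N)$ with coefficients $O(1/N)$. Every fixed power of $u$ is of the same kind. So by Theorem \ref{t:quant}(i) each moment of $\Xi'(g)$ differs from its CUE value by $o(1)$. The CUE moments converge to those of $\mathrm{Sine}(g)$ (see \cite{Me}). The latter variable has finite exponential moments, hence $\Xi'(g)\to\mathrm{Sine}(g)$ in law.

By rotation invariance $\Xi'$ has intensity exactly $1$, as does the sine process. Approximation in $L^1$ therefore extends the convergence to all $g\in C_c^1(\mathbb R)$. By Step 1, $\Xi(g)\to\mathrm{Sine}(g)$ in law for all such $g$. This is equivalent to the convergence in law of $\Xi$ to the sine process \cite{Kal}.
\end{proof}

\end{document}
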